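# HyperKähler Manifolds and Birational Transformations in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the two sides of any flop of projective hyperKähler manifolds are locally complex conjugate, and that every smooth fibre of such a flop is paved by affine spaces. A smooth fibre of maximal dimension is a flag variety with a cotangent neighbourhood, provided that its non-free rational curves of least degree, if there are any, are unobstructed. In Picard number one the flop is then a stratified Mukai flop of type $A$, $D$ or $E_6$.

## §1 Introduction and statement of main theorem

This paper takes up Mukai's problem [Mu] on birational maps between hyperKähler manifolds, with no restriction on the dimension.

**Theorem 1.1.** *A birational map between hyperKähler manifolds of dimension $2n$ is a composition of flops between hyperKähler manifolds. Let $X\to Z\leftarrow X^+$ be such a flop, and let $F$, $F^+$ be the reduced fibres over a point $z\in Z$.*

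1. *A neighbourhood of $F^+$ in $X^+$ is antiholomorphically isomorphic to a neighbourhood of $F$ in $X$, by a map taking $F^+$ to $F$.*
2. *If $F$ is smooth, it carries a $\mathbb C^*$-action whose fixed components are flag varieties.*
3. *Suppose that $F$ is smooth of maximal dimension. Assume either that $F$ satisfies condition* (U) *below, or that $\operatorname{Aut}^0(F)$ has no nontrivial characters. Then $F$ is a flag variety, and near $F$ the manifold $X$ is isomorphic to $T^*F\times\mathbb C^{2l}$, where $l=n-\dim F$.*

A hyperKähler manifold means a projective manifold with a holomorphic symplectic form. A flag variety is a projective quotient of a semisimple group, possibly a point. If the symplectic leaf of $Z$ through $z$ has dimension $2l$, then $\dim F\le n-l$ by [Kal]. We say that $F$ has *maximal dimension* when equality holds.

A curve $f:\mathbb P^1\to F$ is *free* if $H^1(f^*T_F(-1))=0$, and $F$ is *convex* if all its rational curves are free. The condition in (3) is weaker than convexity:

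> **(U)** For some polarization of $F$, the curves of least degree among the non-free rational curves satisfy $H^1(f^*T_F)=0$.

An elementary transformation of Mukai exchanges $\mathbb P^r$ and the dual projective space. A Hermitian form identifies that dual with the complex conjugate of $\mathbb P^r$. Part (1) says that this description is valid for every flop, however singular its fibres. It is a symplectic counterpart of Kollár's local involution for threefold flops [Ko]. Part (3) identifies the flop itself; see Corollary 3.2.

In dimension four, Burns, Hu and Luo [BHL] solved Mukai's problem under a normality assumption, which Wierzba and Wiśniewski [WW] removed. Isolated singularities in higher dimension are treated in [CMS] and [LL]. The behaviour in codimension two, conjectured by Hu and Yau [HY], is established in [ASV]. The stratified Mukai flops were found by Markman [Ma] and Namikawa [Na]. The existence of a decomposition into flops is Kawamata's theorem [Ka], and the smoothness of the intermediate models was also known. What we add is (1)–(3).

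The proof rests on two recent preprints, whose statements are recalled in §2. One is the theorem of Namikawa and Odaka [NO] that the singularities of $Z$ are hyperKähler cones; see also [Od]. The other is Li's proof [Li] of the Campana–Peternell conjecture, which we use for (2) and (3).

Part (1) follows quickly once $SU(2)$ acts on the cone. That action is constructed in [NO] under additional hypotheses, and in [LL] for isolated singularities. Part (1) is also close in spirit to the deformation results of [AV]. The study of the weights of a $\mathbb C^*$-action along a fibre follows [Kal] and [LL].

Most of the work lies in (3), because a smooth Lagrangian fibre need not be convex.

**Example.** Let $e\in\mathfrak{sp}_4$ be a nilpotent element of rank one, with image spanned by $a\in\mathbb C^4$. The Springer resolution of the Slodowy slice at $e$ is a symplectic fourfold. Its central fibre consists of the isotropic flags $V_1\subset V_2$ with $a\in V_2$. This is the blowup of $\mathbb P^2$ at a point. It is smooth and Lagrangian, it satisfies (U), and it is not homogeneous.

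This resolution contracts a divisor. We shall see that under (U) a failure of convexity always forces an exceptional divisor. We have not been able to remove the alternative hypotheses in (3), although we know of no flop for which its conclusion fails. Singular fibres are not classified here.

## §2 Some General Lemmas

**Definition 2.1.** A *flop* is a diagram $X\to Z\leftarrow X^+$ of small birational morphisms of normal projective varieties, with $K_X$ trivial, such that for some Weil divisor $\Delta$ on $Z$
$$X=\operatorname{Proj}\bigoplus_{k\ge0}\mathcal O_Z(k\Delta),\qquad X^+=\operatorname{Proj}\bigoplus_{k\ge0}\mathcal O_Z(-k\Delta).$$

From now on $X$ is hyperKähler. Nothing is assumed about the singularities of $X^+$.

**Lemma 2.2.** *The germ $(Z,z)$ is isomorphic to the germ at the vertex $o$ of an affine symplectic variety $S$ with the following structures.*

(a) *A $\mathbb C^*$-action which contracts $S$ to $o$ as $\lambda\to0$, and for which the symplectic form $\sigma$ has weight $2$.*

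(b) *An antiholomorphic automorphism $j$ which fixes $o$, and whose restriction to $S_{\rm reg}$ is homotopic to the identity.*

*Proof.* The variety $Z$ is projective and has a projective symplectic resolution. By [NO, Theorem 1.1], its germ at $z$ is isomorphic to the germ of the metric tangent cone $S$ of a singular Ricci-flat metric on $Z$, and $S_{\rm reg}$ is a hyperKähler cone. We also use the following facts from [DS].

- $S$ is a normal affine variety, whose coordinate ring is spanned by the homogeneous holomorphic functions.
- $S$ is a noncollapsed limit of Ricci-flat manifolds.
- The metric regular set is $S_{\rm reg}$, and $S$ is its metric completion.

Let $r$ be the radius, $R=r\partial_r$, and $I,J,K$ the complex structures. The fields $IR,JR,KR$ on $S_{\rm reg}$ are Killing, preserve $r$, and span $\mathfrak{su}(2)$. We check that each field $V$ in their span is complete.

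Work in a ball about $o$, where $V$ is bounded, and fix $T>0$. Let $B_\epsilon$ be the set of regular points whose trajectory comes within $\epsilon$ of the singular set at some time in $[-T,T]$. By [CN], the $\epsilon$-neighbourhood of the singular set has volume $O(\epsilon^3)$. The flow preserves volume, so sampling trajectories at times $\epsilon$ apart gives $\operatorname{vol}B_\epsilon=O(\epsilon^2)$.

Let $B$ be the closed set of regular points whose trajectory is not defined on all of $[-T,T]$. If $x\notin B_\epsilon$, the ball of radius $\epsilon/2$ about $x$ flows isometrically along with $x$. Thus $B_\epsilon$ contains the $\epsilon/2$-neighbourhood of $B$, and $B$ has Hausdorff codimension at least two.

A path with endpoints outside $B$ can therefore be moved off $B$ with an arbitrarily small change of length. Hence the flow preserves distances on a dense set, and extends to isometries of $S$. Isometries preserve the regular set, so $V$ is complete.

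By Palais' theorem we obtain an action of $SU(2)$. In particular the flow of $IR$ has period $2\pi$, so all homogeneous functions have integral degree. The form $\omega_J+i\omega_K$ has degree $2$, which proves (a). The element $j=\exp(\frac\pi2JR)$ carries $I$ to $-I$. As $SU(2)$ is connected, this proves (b). ∎

The divisor class group of $S$ agrees with that of its germ at $o$, because $S$ is a normal Cohen–Macaulay cone of dimension at least three [Fl]. So we may regard $\Delta$ as a $\mathbb C^*$-invariant divisor on $S$.

The Poisson bracket has weight $-2$, so its rank $2l$ at $o$ is attained on $2l$ functions of weight one. Their Hamiltonian fields commute and are locally nilpotent. They give a graded decomposition $S=S_0\times\mathbb C^{2l}$, and the class of $\Delta$ comes from $S_0$. Put
$$\pi:Y=\operatorname{Proj}\bigoplus_{k\ge0}\mathcal O_{S_0}(k\Delta)\longrightarrow S_0 .$$
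Near $F$ we have $X\simeq Y\times\mathbb C^{2l}$. Since $\mathbb C^*$ contracts $Y$ towards $F$, the whole of $Y$ is smooth. Thus $\pi$ is a small equivariant symplectic resolution, with a form $\sigma$ of weight $2$ and central fibre $F$.

The fibre $F$ is rationally chain connected [HM]. If it is smooth, it is therefore rationally connected and isotropic, and maximal dimension means that it is Lagrangian in $Y$. As $S_0$ is affine,

$$\text{a complete irreducible curve in } Y \text{ which meets } F \text{ lies in } F.\tag{2.1}$$

Smallness enters the proof of (3) through the next lemma.

**Lemma 2.3 (Ran).** *For every $y\in Y$, the scheme $\operatorname{Hom}(\mathbb P^1,Y;0\mapsto y)$ has dimension at least $3$ at each nonconstant map.*

*Proof.* The scheme $\operatorname{Hom}(\mathbb P^1,Y)$ has dimension at least $\dim Y+1$ at such a map; see [Ra], [WW], and [BHL, Lemma 2.3]. Evaluation at $0$ takes values in the exceptional locus, which has dimension at most $\dim Y-2$. ∎

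**Theorem 2.4 (Li [Li]).** *A smooth complex projective variety which is convex and rationally connected is a flag variety.*

For the rest of the section $F$ is smooth. All $\mathbb C^*$-fixed points of $Y$ lie in $F$. Along a fixed component $P$ write $T_Y|_P=\bigoplus T_a$ for the weight decomposition. The form $\sigma$ pairs $T_a$ perfectly with $T_{2-a}$.

**Lemma 2.5.** *The weights of $T_F$ at fixed points lie in $\{-1,0,1\}$. Those of $T_Y$ lie between $-1$ and $3$.*

*Proof.* A point of $Y$ having a limit as $\lambda\to\infty$ lies in $F$. So $T_a\subset T_F$ for $a\le0$.

Suppose that $T_F$ has a weight $\pm m$ with $m\ge2$. Then some component of $F^{\mu_m}$ has a nontrivial $\mathbb C^*$-action. At the source of that component, $T_F$ contains a vector of weight $a\ge2$. This vector pairs nontrivially with $T_{2-a}\subset T_F$, which contradicts isotropy. The second assertion follows by duality. ∎

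We write
$$T_F|_P=N^-\oplus T_P\oplus N,$$
with weights $-1,0,1$. Then $T_2=\Omega_P$ and $T_3=(N^-)^*$.

**Lemma 2.6.** *Every fixed component $P$ is a flag variety, and $N^-$ is nef on each rational curve in $P$. If $F$ is Lagrangian, the closure of each nontrivial orbit in $F$ is a free curve.*

*Proof.* Let $(f,p)$ be either a map $\mathbb P^1\to P$ with any marked point, or an orbit map $\lambda\mapsto\lambda y$ in $F$ with $p=\infty$. In both cases $f$ is a fixed point of a $\mathbb C^*$-action on $\operatorname{Hom}(\mathbb P^1,Y;p\mapsto f(p))$.

In the second case $f^*T_Y$ is a sum of equivariant line bundles. If a summand $L$ has weight $a$ at $0$ and weight $b$ at $\infty$, then $H^0(L(-p))$ has weights $b+1,\dots,a$, and $H^1(L(-p))$ has weights $a+1,\dots,b$. So in both cases the weights of $H^1(f^*T_Y(-p))$ are at most $3$.

The formal Kuranishi map
$$H^0(f^*T_Y(-p))\longrightarrow H^1(f^*T_Y(-p))$$
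can be chosen equivariant, and it has no linear term. It therefore vanishes on the subspace of weights $\ge2$. The resulting deformations of $f$ pass through $f(p)$, so they lie in $F$ by (2.1). Hence

$$\text{every section of } f^*T_Y(-p) \text{ of weight} \ge2 \text{ is tangent to } F.\tag{2.2}$$

For curves in $P$, this says that $f^*\Omega_P(-1)$ and $f^*(N^-)^*(-1)$ have no sections. So $P$ is convex and $f^*N^-$ is nef.

Let $Y_P$ be the component containing $P$ of the fixed locus of $-1\in\mathbb C^*$. It is a closed symplectic submanifold of $Y$. By Lemma 2.5, $P$ is a connected component of $Y_P\cap F$. The general fibres of $\pi|_{Y_P}$ lie in the kernel of $\sigma|_{Y_P}$ [Kal, Lemma 2.9], so they are finite. The Stein factorization of $\pi|_{Y_P}$ is thus a crepant birational morphism, and $P$ is one of its fibres. By [HM], $P$ is rationally connected, and Theorem 2.4 applies.

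Finally suppose that $F$ is Lagrangian and that an orbit map $f$ is not free. Then $f^*T_F$ has a summand with weights $a<b\le1$. The normal bundle of $F$ has a dual summand with weights $2-a$ and $2-b$. This summand has a nonzero section of weight $2-a\ge2$ vanishing at $\infty$. The section lifts to $f^*T_Y(-p)$, because $H^1(f^*T_F(-p))$ has weights at most $1$. This contradicts (2.2). ∎

## §3 Proof of the main theorem

*Proof.* The argument has seven steps.

**1. Conjugation.** The cone $S$ has a small crepant resolution, so it is terminal. It is therefore Cohen–Macaulay, and singular only in codimension at least three. Hence $H^1(S_{\rm reg}^{\rm an},\mathcal O)=0$, and a holomorphic line bundle on $S_{\rm reg}$ is determined by its first Chern class.

Let $L=\mathcal O(\Delta)|_{S_{\rm reg}}$. The conjugate bundle $\overline{j^*L}$ is holomorphic. Since $j$ is homotopic to the identity, its Chern class is $-c_1(L)$. So it is isomorphic to $L^{-1}$.

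This isomorphism extends to all reflexive powers on $S$. Thus $j$ lifts to an antiholomorphic isomorphism between $\operatorname{Proj}\bigoplus\mathcal O(k\Delta)$ and $\operatorname{Proj}\bigoplus\mathcal O(-k\Delta)$, which proves (1).

In particular $X^+$ is smooth, and the symplectic form of $X$ extends to it. By [Ka] any birational map between hyperKähler manifolds is a composition of flops, and by induction every model in the sequence is hyperKähler. Part (2) is Lemma 2.6.

For (3), let $F$ be smooth and Lagrangian in $Y$. In Steps 2–6 we suppose that $F$ is not convex and reach a contradiction.

**2. The first non-free curves.** Fix a polarization, the one given by (U) if that is our hypothesis. Let $d$ be the least degree of a non-free rational curve, and call a non-free curve of degree $d$ *bad*.

A tree of free curves deforms only to free curves. So every limit of bad curves is irreducible and bad. The limits of a bad curve under $\lambda\to0$ and $\lambda\to\infty$ are invariant, and Lemma 2.6 places each of them in a fixed component. A point whose two limits lie in the same fixed component is itself fixed. It follows that

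$$\text{a bad curve through a fixed point consists of fixed points.}\tag{3.1}$$

On a bad curve in a fixed component, both $T_P$ and $N^-$ are nef. So $\mathbb C^*$ acts on $H^1(T_F(-p))\ne0$ with weight $1$.

This settles the case where $\operatorname{Aut}^0(F)$ has no characters. Indeed, a Levi subgroup containing the image of $\mathbb C^*$ is then semisimple. Choose a closed orbit of it in the projective variety of pointed bad curves, and a maximal torus containing the image of $\mathbb C^*$. Add the characters of $\det H^1(T_F(-p))$ at the finitely many torus-fixed points of this orbit. The sum is Weyl invariant, hence zero. But it is positive on $\mathbb C^*$, a contradiction.

From now on we assume (U). Order the fixed components by the weight of an ample linearized line bundle, so that the limit of a non-fixed point at $\infty$ is higher than its limit at $0$. Let $P$ be a highest component containing a bad curve.

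Under $\operatorname{Aut}^0(P)$ this curve degenerates to a union of Schubert lines, so its class is that of a single Schubert line. By a *line* we mean any curve of this class in $P$. Lines form a projective family, and a line through a given point is determined by its tangent direction. We claim that every line $f:\mathbb P^1\to P$ has the following properties.

(i) $H^1(f^*N)=0$.

(ii) $f^*N^-$ is trivial.

(iii) Each nonzero $s\in H^0(f^*N)$ is a free curve in the total space of $N$.

Property (i) follows from (U). For the other two, recall that the Białynicki-Birula cells of $P$ in $F$ are the total spaces of $N$ and $N^-$. Their normal bundles have a single weight, so they are the pullbacks of $N^-$ and $N$ respectively.

If $N^-$ is nontrivial on a bad line, it has a nonzero section there which vanishes at a point. This section is a curve of degree $d$, and $f^*N$ is a quotient of $T_F$ along it. So it is bad, contrary to (3.1). Thus $N^-$ has degree zero on lines, and (ii) follows from nefness.

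If the curve $s$ in (iii) were not free in $F$, its limit at $\infty$ would be a bad curve in a higher component. So it is free in $F$. By (ii) it is then free in the total space of $N$.

**3. Coordinates on the attracting set.** Let $\mathcal A\subset Y$ be the set of points whose limit at $0$ lies in $P$, and put $E=T_1$. This is a symplectic bundle, and
$$0\to N\to E\to N^*\to0 .$$
The fibres of $\mathcal A\to P$ have coordinates of weights $1,2,3$. Forgetting the last ones gives a $T_3$-torsor $\mathcal A\to\mathcal U$, where $\mathcal U$ is an $\Omega_P$-torsor over the total space of $E$.

By (ii), a curve in $\mathcal U$ lying over a line lifts uniquely to $\mathcal A$ through any prescribed point over its value at $0$. The normal bundle of $\mathcal A$ is the pullback of $N^-$. So by (ii) again, the deformations of this lift in $Y$ which fix that point remain in $\mathcal A$.

Let $\theta$ be half the contraction of $\sigma$ with the generator of $\mathbb C^*$, so that $d\theta=\sigma$ and $\theta|_F=0$. Choose a local symplectic trivialization of $E$ in which $N$ is constant, and write $e=(s,\eta)\in N\oplus N^*$. For reasons of weight,
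$$\theta|_{\mathcal A}=\tau+\tfrac12(\eta\,ds-s\,d\eta),$$
where $\tau$ vanishes on the fibres over $P$. We use $\tau\in T^*P$ as the remaining fibre coordinate on $\mathcal U$. The image of $F\cap\mathcal A$ is given by $\eta=\tau=0$.

Let $f$ be a line with parameter $\zeta$. Choose such trivializations near the images of the discs $|\zeta|\le1$ and $|\zeta|\ge1$. On the overlap,
$$s_\infty=A(s_0+C\eta_0),\qquad A^t\eta_\infty=\eta_0,$$
with $C$ symmetric. Put $\alpha=A^{-1}dA$. Comparing the two expressions for $\theta$ gives
$$\tau_0-\tau_\infty=c,\qquad c=\tfrac12\,dC(\eta_0,\eta_0)+\eta_0\cdot\alpha(s_0+C\eta_0).$$

Write
$$\langle h\rangle=\frac1{2\pi i}\oint_{|\zeta|=1}h\,\frac{d\zeta}{\zeta^2}.$$
All twists below are taken at $\zeta=0$, so that $\langle\ \rangle$ computes Serre duality. A section $e$ of $f^*E$ then lifts to a curve in $\mathcal U$ with $\tau_0(0)=\xi$ if and only if

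$$\langle c(u)\rangle=\xi(u'(0))\quad\text{for all }u\in H^0(f^*T_P(-1)).\tag{3.2}$$

The lift is unique, since $P$ is convex.

**4. A generating function.** Fix a point $x_0\in P$ on a bad line, and a trivialization near it. Let
$$\mathcal W=\{(f,\eta):\ f\text{ is a line},\ f(0)=x_0,\ 0\ne\eta\in H^0(f^*N^*(-1))\}.$$
This scheme is not empty. On it we have the functions
$$v=f'(0)\in T_{x_0}P,\qquad \nu=\eta'(0)\in N^*_{x_0},\qquad \Theta=\langle C(\eta_0,\eta_0)\rangle .$$
Here $\Theta$ is the pairing of $\eta$ with its image under the connecting map of $0\to N\to E\to N^*\to0$. So it is algebraic and independent of the trivializations.

A tangent vector to $\mathcal W$ consists of $u\in H^0(f^*T_P(-1))$ and variations $\delta\eta_0,\delta\eta_\infty$ with
$$\delta\eta_0(0)=0,\qquad A^t\delta\eta_\infty=\delta\eta_0-\alpha(u)^t\eta_0 .$$

For $s\in H^0(f^*N)$ put
$$b(u,s)=\langle\eta_0\cdot\alpha(u)s_0\rangle .$$
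By (iii), the map $u\mapsto[\alpha(u)s_0]\in H^1(f^*N(-1))$ is onto when $s\neq0$. Hence

$$b(\cdot,s)\ne0\quad\text{for }s\ne0.\tag{3.3}$$

Dually, $u\mapsto[\alpha(u)^t\eta_0]$ maps onto $H^1(f^*N^*(-2))$. The cokernel of this map is the obstruction space of $\nu$. So $\nu:\mathcal W\to N^*_{x_0}$ is a smooth morphism, and $\mathcal W$ is smooth.

**Lemma 3.1.** *Let $x\in N_{x_0}$ and $\xi\in T^*_{x_0}P$. A pair $(f,\eta)\in\mathcal W$ lifts to a curve in $\mathcal U$ with $e(0)=x$ and $\tau_0(0)=\xi$ if and only if it is a critical point of*
$$G_{x,\xi}=\tfrac12\Theta+\nu(x)-\xi(v).$$
*The lift is unique.*

*Proof.* By (i), $\eta$ lifts to a section $e=(s,\eta)$ of $f^*E$. For a tangent vector to $\mathcal W$ we have
$$\eta_0\cdot\alpha(u)(s_0+C\eta_0)=\delta\eta_0\cdot s_0+C(\eta_0,\delta\eta_0)-\delta\eta_\infty\cdot s_\infty .$$
The last term is holomorphic on the outer disc, so $\langle\ \rangle$ kills it. Therefore

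$$\langle c(u)\rangle=\tfrac12\,\delta\Theta+\delta\nu(e(0)).\tag{3.4}$$

Since $\delta v=u'(0)$, equations (3.2) and (3.4) show that the condition is necessary.

Conversely, let $(f,\eta)$ be critical. Apply (3.4) to the tangent vectors with $u=0$. We find that $e(0)-x$ is killed by the derivative at $0$ of every section of $f^*N^*(-1)$. So $e(0)-x$ is the value of a section of $f^*N$, and we may arrange that $e(0)=x$.

By (3.4), the linear form $u\mapsto\langle c(u)\rangle-\xi(u'(0))$ now vanishes on those $u$ which extend to tangent vectors of $\mathcal W$. These $u$ form the kernel of
$$H^0(f^*T_P(-1))\longrightarrow H^1(f^*N^*(-1))=H^0(f^*N(-1))^* .$$
So the linear form equals $-b(\cdot,s')$ for some $s'\in H^0(f^*N(-1))$, which is unique by (3.3). Replacing $e$ by $e+s'$ adds $b(u,s')$ to $\langle c(u)\rangle$, and then (3.2) holds. This gives existence and uniqueness. ∎

**5. The shape of $\mathcal W$.** A critical point of $G_{x,0}$ would give a curve in $Y$ which meets $F$ and has $\eta\ne0$. This is excluded by (2.1). As $\nu$ is smooth, Lagrange multipliers show that

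$$\Theta\text{ has no critical point on any fibre of }\nu.\tag{3.5}$$

Let $W$ be the quotient of $\mathcal W$ by the reparametrizations $\zeta\mapsto a\zeta/(1+t\zeta)$ and the scalings $\eta\mapsto\kappa\eta$. It is projective. By (i), no $\eta$ has a double zero, so $\nu$ never vanishes and $\eta$ is determined by $f$ and $\nu$. We get morphisms
$$[v]:W\to\mathbb P(T_{x_0}P),\qquad [\nu]:W\to\mathbb P(N^*_{x_0}),$$
and $[v]$ is injective on each fibre of $[\nu]$.

The functions $v,\nu,\Theta$ transform by the factors $a$, $a\kappa$, $a\kappa^2$. So $\Theta$ is a section of
$$[\nu]^*\mathcal O(2)\otimes[v]^*\mathcal O(-1).$$
This bundle is anti-ample on the fibres of $[\nu]$. On the other hand, (3.5) says that $\Theta$ cannot vanish identically on a connected component of a fibre. Hence the fibres are finite and $\Theta$ vanishes nowhere.

The map $[\nu]$ is now finite and étale, so each component $W_0$ of $W$ is isomorphic to $\mathbb P(N^*_{x_0})$. Over $W_0$ we have
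$$v=q(\nu)/\Theta$$
for a quadratic map $q:N^*_{x_0}\to T_{x_0}P$ without nonzero zeros. The pair $(\nu,\Theta)$ gives coordinates on the quotient of this part of $\mathcal W$ by the reparametrizations with $a=1$.

For each line, $\Theta$ is an anisotropic quadratic form on $H^0(f^*N^*(-1))$. So this space has dimension at most one. Consequently $[q]:\mathbb P(N^*_{x_0})\to\mathbb P(T_{x_0}P)$ is injective.

**6. A curve which cannot move.** Over $W_0$,
$$G_{x,\xi}=\tfrac12\Theta+\nu(x)-\xi(q(\nu))/\Theta .$$
Differentiating, we see that $(\nu,\Theta)$ is critical exactly when $\Theta=-\nu(x)\neq0$ and $\nu$ lies in the kernel of the quadratic form
$$Q_{x,\xi}(\nu)=2\,\xi(q(\nu))+\nu(x)^2 .$$

There is a covector $\xi_0$ such that $\xi_0\circ q$ has corank one. If $N$ has rank one, take $\xi_0=0$. Otherwise, note that every curve in the image of $[q]$ has even degree, since $[q]$ is injective. So this image contains no projective line. By biduality its dual variety is a hypersurface, and a general tangent hyperplane has nondegenerate contact. Such a hyperplane gives $\xi_0$.

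Let $\nu_0$ span the kernel of $\xi_0\circ q$, and choose $x_1$ with $\nu_0(x_1)\ne0$. The derivative of $\xi\mapsto\det Q_{0,\xi}$ at $\xi_0$ is a nonzero multiple of evaluation at $q(\nu_0)\neq0$. So for small $\epsilon\neq0$ there is a $\xi$ near $\xi_0$ such that $Q_{\epsilon x_1,\xi}$ has corank one. Its kernel is spanned by a vector $\nu$ near $\nu_0$, and thus $\nu(\epsilon x_1)\ne0$.

The critical locus of $G_{\epsilon x_1,\xi}$ over $W_0$ is then nonempty of dimension two. By Lemma 3.1 and Step 3, there is a point $y\in Y$ such that $\operatorname{Hom}(\mathbb P^1,Y;0\mapsto y)$ has dimension two at a nonconstant map. This contradicts Lemma 2.3. Hence $F$ is convex, and it is a flag variety by Theorem 2.4.

**7. The neighbourhood.** Locally along $F$, the Darboux–Weinstein theorem identifies the formal neighbourhood of $F$ in $Y$ with that of the zero section in $T^*F$. Two such identifications differ by the Hamiltonian flow of a section of $\prod_{k\ge2}S^kT_F$.

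The moment map of $T^*F$ is proper and generically finite. So $H^1(F,S^kT_F)=0$ for all $k$, by Grauert–Riemenschneider vanishing. The local identifications can therefore be corrected order by order until they glue.

On both sides $F$ is a fibre of a proper modification. By the formal principle for modifications [Ks], the analytic germs along $F$ are isomorphic. This proves (3), and with it Theorem 1.1. ∎

In Picard number one the possibilities can be listed.

**Corollary 3.2.** *In Theorem 1.1(3), suppose that $F$ has Picard number one. Then $F$ is one of the following:*

- *a Grassmannian $\operatorname{Gr}(k,m)$ with $m\ne2k$;*
- *a spinor variety of $\operatorname{Spin}(2k)$ with $k$ odd;*
- *$E_6/P_1$ or $E_6/P_3$.*

*Near $z$, the flop is the product of $\mathbb C^{2l}$ with the stratified Mukai flop of type $A$, $D$, $E_{6,I}$ or $E_{6,II}$ respectively.*

*Proof.* By Theorem 1.1, $F$ is a flag variety of Picard number one, and the affinization map of $T^*F$ is small. These varieties and their flops are determined in [Na] and [Fu]. ∎

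## §4 The exceptional fibres

The first two parts of Theorem 1.1 have the following consequences, which require neither hypothesis of part (3).

**Corollary 4.1.** *Let $F$ and $F^+$ be the fibres of a flop of hyperKähler manifolds over the same point.*

1. *$F^+$ is the complex conjugate variety of $F$. Their irreducible components correspond bijectively, and the correspondence preserves dimension, normality, smoothness and rationality.*
2. *If $F$ is smooth, it is paved by affine spaces. In particular it is rational, and $H^*(F,\mathbb Z)$ is freely generated by algebraic cycles. If also $\dim F>0$, then $F$ admits a nontrivial $\mathbb C^*$-action.*

*Proof.* The first assertion follows from Theorem 1.1(1) and Chow's theorem.

For the second, Lemmas 2.5 and 2.6 show that the Białynicki-Birula cells of $F$ are vector bundles over flag varieties. Restricting them to the Schubert cells gives the paving. If our action on $F$ is trivial, then $F$ is itself a flag variety, and so it has other, nontrivial, actions. ∎
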